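# No Acceleration without a Regularizer: Optimal Rates for Convex Optimization in Every Norm

Claude

*Autonomous unpublished manuscript*

## Abstract

Accelerated methods are fitted to the geometry of a problem through a uniformly convex regularizer. We prove that no other mechanism gives a better dimension-free exponent. Take any family of norms of unbounded dimension, and let $q\in[2,\infty]$ be the best power of uniform convexity that bounded regularizers achieve on its unit balls. The minimax error of smooth convex minimization after $T$ oracle calls is then $T^{-1-2/q+o(1)}$. The same number $q$ determines the rate for every order of Hölder smoothness. The lower bound holds even for randomized methods that make exponentially many queries in parallel. In particular, dimension-free acceleration is possible in a Banach space exactly when the space is superreflexive. The proof converts an arbitrary method that is accurate at a single horizon into a regularizer.

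## 1 Introduction

We study the composite problem

$$\min_{x\in\mathcal C}\ F(x)=f(x)+h(x), \tag{1}$$

where $f$ is convex and accessed through an oracle, and $h$ is convex and known. The domain $\mathcal C$ is the unit ball of a norm on $\mathbb R^d$, and the smoothness of $f$ is measured in that norm. This covers every symmetric convex body and is invariant under linear changes of variables.

**Example 1.** On an $\ell_a$ or Schatten-$a$ ball with $1<a<\infty$, a power of the norm is a good regularizer. Smooth problems are solved at the rate $T^{-1-2/\max(a,2)}$ in every dimension.

**Example 2.** On a box, the range of every uniformly convex regularizer grows with $d$. The FLAG and FLARE methods of Cheng et al. [1] learn a diagonal regularizer as they run. Under Euclidean smoothness, their $1/T^2$ bound carries a data-dependent factor between $1$ and $d$.

**Example 3.** Structured estimation uses atomic norms, and sums, infimal convolutions and interpolants of norms. For such a norm, failing to find a good regularizer has not been a reason to rule out a fast method of another kind.

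Without any assumption on the norm, conditional gradient steps give the rate $\mathcal O(1/T)$ for smooth $f$. If $\mathcal C$ carries a bounded regularizer that is uniformly convex of power $r$, accelerated mirror descent [2] improves this to

$$F(x_T)-\min_{\mathcal C}F\le\mathcal O\big(T^{-1-2/r}\big).$$

FLAG chooses the regularizer adaptively by combining linear coupling [3] with AdaGrad [4], and later work developed this approach [5, 6]. These works leave a more basic question open. *Once the best regularizer has been chosen, can any other method do better?*

For online learning the answer is essentially no. Srebro, Sridharan and Tewari [7] deduced this from Pisier's martingale theory of uniform convexity [8]. Optimization is harder to bound from below, because all oracle answers must come from one convex function. Matching lower bounds are known for $\ell_a$ and Schatten balls, in some cases up to logarithms [9, 10, 11, 12]. For general norms, Sridharan [13] proved a lower bound in terms of Rademacher averages. It matches mirror descent when those averages are comparable to their martingale versions, and the general case was left open. The affine-invariant accelerated method of d'Aspremont, Guzmán and Jaggi [14] was likewise shown to be optimal only on $\ell_a$ balls. Martínez-Rubio et al. [15] recently treated domains much smaller than the unit ball, where different rates occur.

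In this paper we answer the question for every family of norms. For smoothness of order $\kappa$, the minimax error is

$$T^{\,1-\kappa-\kappa/q+o(1)},$$

where $q$ is the best available power of uniform convexity. To our knowledge, even the qualitative statement that acceleration requires uniform convexity is new.

The difficulty is that a failure of uniform convexity supplies only a martingale. One query may be strongly correlated with all its future increments. We therefore sum the increments over long blocks. When $q>2$, the norm of a block of length $m$ can grow like $m^{1-1/q}$, while its correlation with a fixed query grows only like $\sqrt m$. The normalized blocks are thus hidden from the method and can serve as the pieces of a hard function.

Section 1.1 fixes the setting. Section 2 gives a method that attains the upper bound. Section 3 states the main results, Section 4 draws consequences, and Section 5 concludes. The proofs are in Appendix A.

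### 1.1 Notation, Assumptions and Definitions

**Notation:** $X=(\mathbb R^d,\|\cdot\|)$ is a normed space with unit ball $\mathcal C$ and dual norm $\|\cdot\|_*$. Multilinear forms carry the induced norm. We fix an integer $p\ge1$ and $\nu\in[0,1]$, and put $\kappa=p+\nu$. Positive constants $c,c_0,C$ depend only on $p$, and $C$ may change between occurrences. We write $P_x$ for the degree-$p$ Taylor polynomial of $f$ at $x$, and set $1/\infty=0$.

**Assumptions:**

**A.1** $f$ is convex and $p$ times continuously differentiable, and $\|\nabla^pf(x)-\nabla^pf(y)\|\le\|x-y\|^\nu$ for $x,y\in\mathcal C$.

**A.2** $h$ is convex and continuous on $\mathcal C$.

The case $p=\nu=1$ is ordinary smoothness. The case $\kappa=1$ only bounds the variation of the gradient and corresponds to Lipschitz optimization. A Hölder constant $L$ and a radius $D$ multiply all errors by $LD^\kappa$. By Taylor's formula,

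$$\|\nabla f(y)-\nabla P_x(y)\|_*\le\|y-x\|^{\kappa-1},\qquad x,y\in\mathcal C. \tag{2}$$

**Definitions:** A *$T$-round method* knows $X$ and may use randomness. In each round it submits up to $2^T$ points $x\in\mathcal C$ and receives $P_x$ for each. It then outputs $\hat x\in\mathcal C$. Let

$$R(X,T)=\inf_{\text{methods}}\ \sup_{f\text{ satisfying A.1}}\ \mathbb E\Big[f(\hat x)-\min_{\mathcal C}f\Big].$$

For a family $\mathcal X$ of finite-dimensional spaces, $R(\mathcal X,T)=\sup_{X\in\mathcal X}R(X,T)$.

For $2\le r<\infty$, an *$r$-regularizer with constant $\Lambda$* is a continuous convex function $\psi:\mathcal C\to[0,\Lambda^r]$ such that

$$\psi\Big(\frac{x+y}2\Big)\le\frac{\psi(x)+\psi(y)}2-\frac12\|x-y\|^r,\qquad x,y\in\mathcal C. \tag{3}$$

Taking $y=-x$ shows that $\Lambda\ge1$. By convention, $\psi=0$ is an $\infty$-regularizer with constant $2$. The *index* $q(\mathcal X)\in[2,\infty]$ is the infimum of those $r$ for which all spaces in $\mathcal X$ have $r$-regularizers with a common constant.

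## 2 CLEAR

Algorithm 1, which we call CLEAR (Coupled LEvels with A Regularizer), has three ingredients:

1. a linear coupling of the best point $y$ with a point $z$ selected by the regularizer;
2. a local step on the Taylor model;
3. a cut that moves $z$ whenever the local step makes too little progress.

**Algorithm 1: CLEAR**

*Input:* an $r$-regularizer $\psi$ with constant $\Lambda$.

1. Set $y\gets\arg\min_{\mathcal C}(P_0+h)$.
2. For $n=1,2,4,\dots$, set $\theta=1/n$, $\alpha=\Lambda n^{-1/r}$, $\Delta=4\theta^{\kappa-1}\alpha^\kappa$ and $V=\mathcal C$. While $V\neq\emptyset$, repeat:
   - (a) Set $z\gets\arg\min_V\psi$ and $x\gets(1-\theta)y+\theta z$.
   - (b) Let $x'$ minimize $P_x+h$ over $U=\{(1-\theta)y+\theta w:\ w\in\mathcal C,\ \|w-z\|\le\alpha\}$.
   - (c) If $F(x')\le F(y)-\theta\Delta/2$, set $y\gets x'$.
   - (d) Otherwise, put $\ell(u)=f(x')+\langle\nabla f(x'),u-x'\rangle+h(u)$ and set
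   $$V\gets\{w\in V:\ \ell((1-\theta)y+\theta w)\le F(y)-\theta\Delta\}.$$

*Output:* the current $y$.

**Theorem 1 (Convergence of CLEAR).** *Let A.1 and A.2 hold and let $r\in[2,\infty]$. After $T$ oracle calls,*

$$F(y)-\min_{\mathcal C}F\le C\Lambda^\kappa\,T^{1-\kappa-\kappa/r}.$$

**Remark 1:** Rates of this form are known [2, 12], and the method uses ideas from accelerated level methods [16] and ball-oracle acceleration [17]. We include it because one short proof covers every norm and every $\kappa$. It is deterministic and makes one query at a time. We count oracle calls only.

## 3 Optimality of CLEAR

Our main result is a converse to Theorem 1. It holds in each individual space.

**Theorem 2 (Every fast method yields a regularizer).** *There are constants $c,C>0$ with the following property. Let $X$ be a finite-dimensional normed space, let $2\le q<r<\infty$, and put $\gamma=1/q-1/r$. Suppose that, for a single $T\ge1$,*

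$$R(X,T)<c\,T^{1-\kappa-\kappa/q}. \tag{4}$$

*Then $X$ has an $r$-regularizer with constant $\Lambda\le(2T/\gamma)^{C/\gamma}$.*

The bound on $\Lambda$ does not involve the dimension. Together with Theorem 1, this determines the optimal exponent.

**Theorem 3 (Optimal rates in every norm).** *Let $\mathcal X$ be a family of finite-dimensional normed spaces of unbounded dimension, with index $q$. For every $T\ge1$,*

$$R(\mathcal X,T)\ge c\,T^{1-\kappa-\kappa/q}.$$

*Moreover, $R(\mathcal X,T)=T^{1-\kappa-\kappa/q+o(1)}$. If the infimum defining $q$ is attained, which includes $q=\infty$, then $R(\mathcal X,T)=\Theta(T^{1-\kappa-\kappa/q})$.*

**Remark 2:** The upper bound is deterministic and sequential, and allows any $h$. The lower bound has $h=0$ and allows randomness and $2^T$ queries per round. So none of these features changes the exponent.

**Remark 3:** By [7], the same index governs the minimax regret of online linear optimization. At the level of exponents, minimizing one fixed Lipschitz convex function is therefore as hard as online learning, in every family of norms.

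## 4 Consequences

In this section $p=\nu=1$.

**Corollary 1 (When acceleration is possible).** *For every family $\mathcal X$ of unbounded dimension, either $R(\mathcal X,T)=\Theta(1/T)$ or $R(\mathcal X,T)=\mathcal O(T^{-1-\eta})$ for some $\eta>0$. If $\mathcal X$ consists of the finite-dimensional subspaces of an infinite-dimensional Banach space $Y$, the second case holds if and only if $Y$ is superreflexive.*

Thus no geometry has an intermediate rate such as $1/(T\log T)$. Boxes fall in the first case. In sufficiently high dimension, this removes the logarithm from the lower bound of [10].

Rademacher averages cannot give Corollary 1. James [18] constructed a nonreflexive space $Z$ of type 2. Let $\mathcal X$ consist of the finite-dimensional subspaces of $Z^*$. Their duals are quotients of $Z^{**}$, so they have type 2 with a common constant. The average of $T$ independent symmetric unit functionals then has expected norm $\mathcal O(T^{-1/2})$, as in Euclidean space. Constructions based on such functionals give only the Euclidean lower bound $1/T^2$. The true rate is $\Theta(1/T)$.

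The next statement allows a constant that depends on the dimension.

**Corollary 2 (Universality in a fixed space).** *Suppose that $R(X,T)\le K/T^2$ for all $T$, where $K\ge1$. For every $\eta\in(0,1)$, CLEAR with a suitable regularizer has error at most $(2K)^{C/\eta^2}T^{-2+\eta}$ for all $T$.*

For example, if any method accelerates with a factor $d^{o(1)}$, then for each fixed $\eta$ a regularizer gives the rate $d^{o(1)}T^{-2+\eta}$.

## 5 Conclusions

For every family of norms, the best regularizer gives the best dimension-free exponent, for first-order and higher-order methods alike. A method that improves on it must exploit something beyond smoothness in that norm, such as the gradient structure used by adaptive methods.

Three questions remain. Theorem 2 loses a polynomial factor in $\Lambda$, and we do not know whether this is necessary for sequential methods. Our proof uses the same norm for the domain and for smoothness, so it does not cover general mismatched pairs. Finally, our regularizer is defined by a supremum over martingales, and we give no efficient way to compute it.

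## Appendix A: Proofs

Theorem 1 has a direct proof. The proof of Theorem 2 has four steps.

1. A one-sided smoothing of the maximum hides later pieces behind earlier ones, with no logarithmic loss (Lemma 1).
2. If a fast method exists, every unpredictable sequence of functionals has a short convex combination (Lemma 2). Blocking amplifies this property (Lemma 3).
3. Normalized blocks of any martingale form such a sequence. This gives a recursion for the growth of martingales (Lemmas 4 and 5).
4. Slow growth of martingales yields a regularizer (Lemma 6).

The truncated-oracle argument in L2 follows Nemirovski [19], and blocking is a classical device of James [20]. Lemma 6 is a quantitative form of Pisier's renorming argument [8]; see also [7].

### A.1 Proof of Theorem 1

Let $x^*$ be a minimizer and $F^*=F(x^*)$. Suppose that $x'$ minimizes $P_x+h$ over a convex set $U\subseteq\mathcal C$ contained in the ball of radius $\varrho$ about $x$. First-order optimality gives $\langle\nabla P_x(x'),u-x'\rangle+h(u)-h(x')\ge0$ for $u\in U$. By (2), the minorant $\ell\le F$ of Step (d) satisfies

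$$\ell(u)\ge F(x')-2\varrho^\kappa,\qquad u\in U. \tag{5}$$

Taking $x=0$ and $\varrho=1$ shows that the initial gap is at most $2$.

Consider the phase with parameter $n$. If it ends with $F(y)-F^*\ge\Delta$, then this held throughout the phase. At each cut we would have

$$\ell((1-\theta)y+\theta x^*)\le(1-\theta)F(y)+\theta F^*\le F(y)-\theta\Delta,$$

so $x^*$ would never leave $V$. Hence each phase ends with gap below $\Delta$.

The first phase has $\Delta\ge4$, and $\Delta$ shrinks by a factor of at most $4^\kappa$ between phases. Each phase thus starts with gap at most $4^\kappa\Delta$, and Step (c) succeeds at most $2\cdot4^\kappa n$ times.

In Step (d), apply (5) with $\varrho=\theta\alpha$. Since $2(\theta\alpha)^\kappa=\theta\Delta/2$, we get $\ell>F(y)-\theta\Delta$ on $U$. So every $w$ that survives the cut has $\|w-z\|>\alpha$. If $r=\infty$, then $\alpha=2$ and nothing survives. Otherwise, (3) and $\psi(z)\le\psi((z+w)/2)$ give

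$$\psi(w)\ge\psi(z)+\|w-z\|^r>\psi(z)+\Lambda^r/n.$$

There are therefore at most $n+1$ cuts.

Each iteration makes two oracle calls, so all phases up to $n$ cost at most $Cn$ calls. The gap is then at most $4\Lambda^\kappa n^{1-\kappa-\kappa/r}$. For budgets too small to finish the first phase, the initial bound suffices. ∎

### A.2 Proof of Theorem 2

We first construct the smoothed maximum.

**Lemma 1 (Smooth Chain).** *For every $\tau>0$ there are convex $C^{p+1}$ functions $\Phi_s:\mathbb R^s\to\mathbb R$, $s\ge1$, with the following properties.*

1. *$v_s-(p+2)(s-1)\tau\le\Phi_s(v)\le\max_iv_i$.*
2. *If $t\le s$ and $|v_i|<\tau/2$ for all $i\ge t$, then $\Phi_s(v)=\Phi_t(v_1,\dots,v_t)$.*
3. *With respect to $\|\cdot\|_\infty$, we have $\|\nabla^j\Phi_s\|\le C\tau^{1-j}$ for $1\le j\le p+1$, uniformly in $s$.*

*Proof.* Put

$$\chi(u)=\int_0^{\max(u,0)}(1-e^{-t})^{p+1}\,dt.$$

This function is convex and $C^{p+1}$, with $0\le\chi'<1$. For $u\ge0$ we have $e^{-u}\le1-\chi'(u)\le(p+1)e^{-u}$. Also, $\chi'$ is a polynomial in $e^{-u}$ on that half-line. Consequently, for all $u$,

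$$u-(p+1)\le\chi(u)\le\max(u,0),\qquad |\chi^{(l)}(u)|\le C(1-\chi'(u))\quad(2\le l\le p+1). \tag{6}$$

Define $\phi_s=v_s$ and, for $i<s$,

$$u_i=\frac{\phi_{i+1}-v_i}{\tau}-1,\qquad\phi_i=v_i+\tau\chi(u_i).$$

Set $\Phi_s=\phi_1$. Each $\phi_i$ is convex, because $\chi$ is convex and nondecreasing.

By (6), $\phi_{i+1}-(p+2)\tau\le\phi_i\le\max(v_i,\phi_{i+1})$, which proves property 1. In property 2 we may assume $t<s$. Then $\phi_{t+1}<\tau/2$ and $v_t>-\tau/2$, so $u_t<0$ and $\phi_t=v_t$.

For property 3, differentiate along a line whose direction has $\ell_\infty$ norm at most $1$, and put $a_i=\chi'(u_i)$. The identity $\phi_i'=(1-a_i)v_i'+a_i\phi_{i+1}'$ gives $|\phi_i'|\le1$.

Let $j\ge2$, and assume the bounds of lower order hold uniformly in $i$ and $s$. Then $|u_i^{(l)}|\le C\tau^{-l}$ for $1\le l<j$. In Faà di Bruno's formula for $\phi_i^{(j)}$, one term is $a_i\phi_{i+1}^{(j)}$. Every other term is a multiple of $\tau\chi^{(l)}(u_i)$ with $l\ge2$, times derivatives of $u_i$ whose orders are below $j$ and sum to $j$. By (6),

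$$|\phi_i^{(j)}|\le a_i|\phi_{i+1}^{(j)}|+(1-a_i)C\tau^{1-j}.$$

Since $\phi_s^{(j)}=0$, downward induction on $i$ gives $|\phi_i^{(j)}|\le C\tau^{1-j}$. Polarization bounds the multilinear norms. ∎

Let $\mathcal A_0\subseteq\mathcal A_1\subseteq\cdots$ be a filtration of a finite probability space. Call an adapted sequence of functionals with $\|g_k\|_*\le1$ *$(\delta,\pi)$-diffuse* if

$$\Pr\big(|\langle g_k,x\rangle|>\delta\mid\mathcal A_{k-1}\big)\le\pi\qquad\text{for all }k\text{ and all }x\in\mathcal C.$$

The *margin* of a finite set of functionals is

$$\mu=\min_{g\in\operatorname{conv}\{g_k\}}\|g\|_*=\max_{x\in\mathcal C}\min_k\langle g_k,x\rangle,$$

where the equality is the minimax theorem. From now on, $s=T+1$ and $b=8(p+2)$.

**Lemma 2 (Hard Instance).** *There is $c_0>0$ with the following property. Let $\beta\in(0,1]$, and suppose that some $(\beta/(bs),\pi)$-diffuse sequence $g_1,\dots,g_s$ has $\Pr(\mu>\beta)>s^22^s\pi$. Then $R(X,T)\ge c_0\beta^\kappa T^{1-\kappa}$.*

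*Proof.* Take $\tau=\beta/(2(p+2)s)$, so that $\beta/(bs)=\tau/4$. Define

$$f_t(x)=\Phi_t(\langle g_1,x\rangle,\dots,\langle g_t,x\rangle).$$

By Lemma 1,

$$\|\nabla^pf_s(x)-\nabla^pf_s(y)\|\le C\tau^{1-p}\min\{1,\|x-y\|/\tau\}\le C\tau^{1-\kappa}\|x-y\|^\nu.$$

So $\lambda f_s$ satisfies A.1 for $\lambda=\tau^{\kappa-1}/C$.

Fix a method and its random seed. Simulate it by answering round $t$ with $\lambda f_t$, extending the method arbitrarily to inconsistent transcripts. Regard its output as a query in round $s$. Every simulated query of round $t$ is $\mathcal A_{t-1}$-measurable.

Let $\mathcal G$ be the event that $|\langle g_k,x\rangle|\le\tau/4$ for every $t$, every simulated query $x$ of round $t$, and every $k\ge t$. There are at most $s^22^T$ such pairs $(x,k)$. Hence

$$\Pr(\mathcal G^c)\le s^22^T\pi<\tfrac12\Pr(\mu>\beta).$$

On $\mathcal G$, property 2 shows that $f_s=f_t$ near each query of round $t$. By induction, the simulation coincides with the actual run on $\lambda f_s$. Property 1 then gives

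$$f_s(\hat x)\ge-\tau/4-(p+2)(s-1)\tau\ge-\beta/2.$$

If $\mu>\beta$, property 1 and the symmetry of $\mathcal C$ give $\min_{\mathcal C}f_s\le-\beta$.

Now draw $\lambda f_s$ from its distribution conditioned on $\mu>\beta$. For every seed, the expected error is at least $\lambda\beta/4$. Averaging over seeds gives $R(X,T)\ge\lambda\beta/4\ge c_0\beta^\kappa T^{1-\kappa}$. ∎

We take $c=4^{-p-1}c_0$ in Theorems 2 and 3. In Lemmas 3 and 5 we assume (4) and put $\beta=s^{-1/q}$. Since $s\le2T$, (4) gives $R(X,T)<c_0\beta^\kappa T^{1-\kappa}$. By Lemma 2,

$$\text{every }(\beta/(bs),\pi)\text{-diffuse sequence of length }s\text{ has }\Pr(\mu>\beta)\le s^22^s\pi. \tag{7}$$

**Lemma 3 (Blocking).** *Let $n=s^J$ with $J\ge1$, and let $g_1,\dots,g_n$ be $(\beta^J/(bs),\pi)$-diffuse. Outside an event of probability at most $n^34^n\pi$, every $x\in\mathcal C$ satisfies*

$$\sum_{k=1}^n\max\{\langle g_k,x\rangle,0\}\le2s\,n^{1-1/q}.$$

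*Proof.* For $S\subseteq\{1,\dots,n\}$, let $\mu(S)$ be the margin of $\{g_k:k\in S\}$. Let $g_S$ be a point of minimum norm in their convex hull, chosen as a function of these functionals.

Suppose $|S|=s^j$ with $1\le j\le J$. Split $S$ into $s$ consecutive parts $S_1,\dots,S_s$ of equal size, and put

$$\tilde g_i=\beta^{1-j}g_{S_i}\,\mathbf 1\{\mu(S_i)\le\beta^{j-1}\}.$$

This sequence lies in the dual unit ball and is adapted to the filtration $(\mathcal A_{\max S_i})_i$, started at $\mathcal A_0$. Moreover,

$$|\langle\tilde g_i,x\rangle|\le\beta^{1-j}\max_{k\in S_i}|\langle g_k,x\rangle|.$$

Since $\beta^{1-j+J}\le\beta$, a union bound shows that the sequence is $(\beta/(bs),n\pi)$-diffuse. By (7), its margin exceeds $\beta$ with probability at most $s^22^sn\pi$. The union of these events over all $S$ has probability at most $n^34^n\pi$.

Outside this union, $\mu(S)\le\beta^j$ whenever $|S|=s^j$ and $0\le j\le J$. This is clear for $j=0$. If it holds for $j-1$, all the indicators above equal one, so some convex combination of the $g_{S_i}$ has norm at most $\beta^j$.

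Fix $x\in\mathcal C$, and let $a_1\ge\dots\ge a_n$ be the sorted values $\langle g_k,x\rangle$. For $j=\lfloor\log_si\rfloor$, the indices of the largest $s^j$ values form a set with margin at least $a_i$. Therefore $a_i\le\beta^j\le s\,i^{-1/q}$. Summing over $i$ and using $q\ge2$ proves the claim. ∎

We measure the growth of martingales in the dual space by

$$\rho_m=\sup\ \mathbb E\Big\|\sum_{t=1}^m\epsilon_t\xi_t\Big\|_*.$$

Here the $\epsilon_t$ are independent uniform signs. The supremum is over *predictable* $\xi_t=\xi_t(\epsilon_1,\dots,\epsilon_{t-1})$ with $\|\xi_t\|_*\le1$. The sequence $\rho_m$ is nondecreasing, and $\rho_1=1$.

**Lemma 4 (Tails).** *Every such sum satisfies $\Pr\big(\|\sum_{t\le m}\epsilon_t\xi_t\|_*>3j\rho_m\big)\le2^{-j}$ for integers $j\ge1$.*

*Proof.* By Doob's maximal inequality, the partial sums reach norm $2\rho_m$ with probability at most $1/2$. When they first do so, their norm is at most $2\rho_m+1\le3\rho_m$. Restart the sum at that time and repeat, conditioning on the past. The probability of $j$ restarts is at most $2^{-j}$. With fewer than $j$ restarts, the total norm is at most $3j\rho_m$. ∎

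The next lemma turns the existence of a fast method into a bound on all martingales.

**Lemma 5 (Recursion).** *Let $n=s^J$ with $J\ge1$, and put $H=4bn^2$. For every $m\ge1$,*

$$\rho_{nm}\le45s\,n^{1-1/q}(\log_2n)\,\big(\rho_m+H\sqrt m\big).$$

*Proof.* Split a predictable sum of length $nm$ into consecutive block sums $G_1,\dots,G_n$ of length $m$. Let $\mathcal A_k$ be generated by the signs in the first $k$ blocks. Define

$$Q=\rho_m+H\sqrt m,\qquad w_k=\max\{\|G_k\|_*,Q\},\qquad g_k=G_k/w_k,\qquad W=\max_kw_k.$$

Put $\delta=\beta^J/(bs)$. Since $\beta^J=n^{-1/q}\ge n^{-1/2}$ and $s\le n$, we have $\delta H\ge4\sqrt n$. For fixed $x\in\mathcal C$, the scalar $\langle G_k,x\rangle$ is a sum of $m$ martingale differences bounded by one. Azuma's inequality gives

$$\Pr\big(|\langle g_k,x\rangle|>\delta\mid\mathcal A_{k-1}\big)\le\Pr\big(|\langle G_k,x\rangle|>\delta H\sqrt m\mid\mathcal A_{k-1}\big)\le2e^{-8n}.$$

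Thus Lemma 3 applies, and its exceptional event has probability at most $2n^34^ne^{-8n}\le n^{-2}$. Outside that event,

$$\Big\|\sum_kG_k\Big\|_*=\max_{x\in\mathcal C}\sum_kw_k\langle g_k,x\rangle\le2s\,n^{1-1/q}\,W.$$

On that event the norm is at most $nW$. By Cauchy–Schwarz,

$$\mathbb E\Big\|\sum_kG_k\Big\|_*\le3s\,n^{1-1/q}(\mathbb EW^2)^{1/2}.$$

It remains to bound $W$. Lemma 4, applied conditionally to each block, gives $\Pr(W>3jQ)\le n2^{-j}$. Hence $W/(3Q)\le\lceil\log_2n\rceil+\zeta$, where $\zeta$ is a nonnegative integer variable with $\Pr(\zeta>i)\le2^{-i}$. Since $\mathbb E\zeta^2\le\sum_{i\ge0}(2i+1)2^{-i}=6$, we obtain $(\mathbb EW^2)^{1/2}\le15Q\log_2n$. ∎

The last lemma does not use (4).

**Lemma 6 (Regularizer).** *Suppose that $\rho_m\le Am^{1-1/q_1}$ for all $m$, where $2\le q_1<r<\infty$. Then $X$ has an $r$-regularizer with constant at most $16Ar/(r-q_1)$.*

*Proof.* Consider a finite martingale $M_t=M_{t-1}+\epsilon_tu_t$ in $\mathcal C$, with predictable $u_t$, deterministic $M_0$ and final value $M$. Necessarily $\|u_t\|\le1$. For $\alpha\in(0,1]$, let $N_\alpha$ count the steps with $\|u_t\|>\alpha$, and put $m=\lceil(2A/\alpha)^{q_1}\rceil$.

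At the first $m$ such steps, let $\xi_t$ be a norming functional of $u_t$. At all other steps let $\xi_t=0$. Orthogonality of martingale differences gives

$$\alpha m\Pr(N_\alpha\ge m)\le\mathbb E\sum_t\langle\xi_t,u_t\rangle=\mathbb E\Big\langle\sum_t\epsilon_t\xi_t,\,M\Big\rangle\le\mathbb E\Big\|\sum_t\epsilon_t\xi_t\Big\|_*\le\rho_m.$$

To justify the last inequality, let $B_j(G)=\sup\mathbb E\|G+\sum_{t\le j}\epsilon_t\xi'_t\|_*$, taken over predictable $\xi'_t$ in the dual unit ball. Then $B_j(G)\ge\|G\|_*$, and $B_j(G)\ge\frac12(B_{j-1}(G+\xi)+B_{j-1}(G-\xi))$ whenever $\|\xi\|_*\le1$. If $n_t$ counts the nonzero terms up to time $t$, it follows that $B_{m-n_t}(\sum_{i\le t}\epsilon_i\xi_i)$ is a supermartingale starting at $\rho_m$.

Our choice of $m$ now gives $\Pr(N_\alpha\ge m)\le1/2$. Restarting after every $m$ such steps gives $\Pr(N_\alpha\ge jm)\le2^{-j}$. So $\mathbb EN_\alpha\le2m\le4(2A/\alpha)^{q_1}$, and

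$$\mathbb E\sum_t\|u_t\|^r=\int_0^1r\alpha^{r-1}\,\mathbb EN_\alpha\,d\alpha\le D_0:=\frac{4(2A)^{q_1}r}{r-q_1}.$$

Let $\Psi(x)\in[0,D_0]$ be the supremum of the left side over such martingales with $M_0=x$. A martingale may first step from $(x+y)/2$ to $x$ or $y$ and then continue from there. Hence

$$\Psi\Big(\frac{x+y}2\Big)\ge\frac{\Psi(x)+\Psi(y)}2+\Big\|\frac{x-y}2\Big\|^r.$$

A bounded midpoint-concave function is concave and continuous on the interior of its domain, by the Bernstein–Doetsch theorem. Therefore

$$\psi(x)=\tfrac12\,4^r\big(D_0-\Psi(x/2)\big)$$

is continuous and convex on $\mathcal C$ and satisfies (3). Its values lie in $[0,4^rD_0/2]$, which gives the stated constant. ∎

**Proof of Theorem 2.** Define $q_1$ by $1/q_1=1/q-\gamma/2$. Let $n$ be the least power of $s$ with $n\ge(540s/\gamma)^{4/\gamma}$. Since $\log_2n\le(6/\gamma)n^{\gamma/4}$, we have $90s\log_2n\le n^{\gamma/2}$. Lemma 5 becomes

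$$\rho_{nm}\le\tfrac12\,n^{1-1/q_1}\big(\rho_m+H\sqrt m\big).$$

Because $\sqrt m\le m^{1-1/q_1}$, induction from $\rho_1=1$ gives $\rho_m\le Hm^{1-1/q_1}$ for $m=1,n,n^2,\dots$. By monotonicity, $\rho_m\le nHm^{1-1/q_1}$ for all $m$.

Apply Lemma 6 with $A=nH=4bn^3$, noting that $r/(r-q_1)\le1/\gamma$. This yields

$$\Lambda\le64bn^3/\gamma\le(2T/\gamma)^{C/\gamma}.\qquad∎$$

### A.3 Proofs of Theorem 3 and the Corollaries

**Proof of Theorem 3.** The upper bounds follow from Theorem 1.

Suppose that $q>2$ and that the lower bound fails at some $T$. By continuity, $R(\mathcal X,T)<cT^{1-\kappa-\kappa/q'}$ for some finite $q'\in[2,q)$. Choose $r\in(q',q)$. Theorem 2 gives $r$-regularizers with a common constant on all spaces in $\mathcal X$, contradicting the definition of $q$.

Now let $q=2$. Dvoretzky's theorem [21] states that every normed space of sufficiently large dimension contains an almost Euclidean subspace of any prescribed dimension. For every $m$, some $X\in\mathcal X$ therefore has functionals $e_1,\dots,e_{sm}$ with

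$$\tfrac23\|a\|_2\le\Big\|\sum_ta_te_t\Big\|_*\le\|a\|_2\qquad\text{for all }a\in\mathbb R^{sm}.$$

Split these into $s$ blocks, and let $g_k$ be $m^{-1/2}\sum\epsilon_te_t$ over block $k$. The margin always exceeds $\beta=1/(2\sqrt s)$. Since $\sum_t\langle e_t,x\rangle^2\le1$ for $x\in\mathcal C$, Hoeffding's inequality shows that the sequence is $(\delta,2e^{-m\delta^2/2})$-diffuse for every $\delta>0$. For large $m$, Lemma 2 gives

$$R(X,T)\ge c_0\beta^\kappa T^{1-\kappa}\ge c\,T^{1-\kappa-\kappa/2}.\qquad∎$$

**Proof of Corollary 1.** By Theorem 3, the two cases are $q=\infty$ and $q<\infty$.

If $Y$ is superreflexive, Pisier's theorem [8] gives an equivalent norm $|\cdot|$, a finite $r\ge2$ and $a>0$ such that

$$\Big|\frac{x+y}2\Big|^r+a|x-y|^r\le\frac{|x|^r+|y|^r}2.$$

A multiple of $|\cdot|^r$ is then an $r$-regularizer on every subspace, with a common constant. So $q<\infty$.

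If $Y$ is not superreflexive, James's theorem [22] gives $\alpha>0$ and arbitrarily long dyadic martingales in its unit ball whose increments all have norm at least $\alpha$. Each lies in a finite-dimensional subspace. By (3), the expectation of an $r$-regularizer rises by at least $(2\alpha)^r/2$ at each step. No common constant is possible for finite $r$, so $q=\infty$. ∎

**Proof of Corollary 2.** Set $2/q=1-\eta/2$ and $2/r=1-\eta$, so that $\gamma=\eta/4$. Condition (4) holds at $T=\lceil(2K/c)^{2/\eta}\rceil$. Theorem 2 gives an $r$-regularizer with $\Lambda\le(2K)^{C/\eta^2}$, and Theorem 1 completes the proof. ∎
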